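\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Dqc}{\mathsf{D}_{\mathrm{qc}}}
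\newcommand{\K}{\mathsf{K}_0}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\amp}{amp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\title{The length of perfect generators on algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how far the perfect complexes that generate the derived category of a stack with a good moduli space can be from vector bundles. If the stack has affine diagonal and the moduli space has dimension $d$, then complexes of Tor-amplitude $[-d,0]$ generate the derived category and the Grothendieck group. For every $d$ this is optimal, even for smooth stacks with projective moduli space. Thus no fixed length gives a substitute for the resolution property. When the moduli space is affine, two-term complexes suffice in every dimension. We also obtain a stack with projective good moduli space and no perfect obstruction theory. The upper bound comes from a quantitative local-global principle for compact generation.
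\end{abstract}
\maketitle

\section*{Introduction}
A perfect complex has \emph{length} $\leq n$ if its Tor-amplitude lies in an interval $[m-n,m]$. The complexes of length $0$ are the shifts of vector bundles. We begin with an upper bound.

\begin{maintheorem}\label{T:A}
Let $X$ be an algebraic stack of finite type over a field, with affine diagonal and with a good moduli space of dimension $d$. Then the perfect complexes of Tor-amplitude in $[-d,0]$ compactly generate $\Dqc(X)$, and their classes generate $\K(X)$. Every coherent sheaf on $X$ is a quotient of $\HH^0(P)$ for such a complex $P$.
\end{maintheorem}

Compact generation itself is known here, by the work of Hall--Rydh \cite{HR} and Alper--Hall--Rydh \cite{AHR}. Their generators are built from local vector bundles by repeated use of Thomason's localization theorem, which gives no control on length. Since infinitely many generators are usually needed, it does not give a finite bound. The bound $d$ also holds for noetherian algebraic spaces, for stacks with finite inertia, and for twisted complexes (Corollary~\ref{C:finite} and Example~\ref{E:azumaya}).

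One could hope for much more. Quotient stacks in geometric invariant theory are generated by vector bundles, and Totaro asked whether every smooth stack with affine diagonal has the resolution property \cite[Question~2]{Tot}. Failing that, one could hope for generators of some fixed length. Our second result shows that Theorem~\ref{T:A} cannot be improved for any $d$.

\begin{maintheorem}\label{T:B}
Over every field of characteristic zero there is a smooth irreducible algebraic stack $X$ of finite type, with affine diagonal and good moduli space $\PP^1$, with the following property. For every $d\geq 1$, the perfect complexes of length $<d$ on the $d$-fold product $X^d$ generate neither $\Dqc(X^d)$ nor $\K(X^d)$.
\end{maintheorem}

The stack $X$ is the union of two open substacks of the form $[\A^{30}/G]$ with $G$ reductive. The case $d=1$ says that the answer to Totaro's question is negative; the point of the theorem is that the failure persists at every length. There are singular examples in every characteristic (Example~\ref{E:torus}).

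Theorem~\ref{T:A} follows from a local-global principle. Define the \emph{amplitude} $\amp(X)$ of a noetherian stack $X$ as the least $n$ such that, for every $M\in\Dqc(X)$, the morphisms $E\to M$ from compact complexes of Tor-amplitude in $[-n,0]$ are jointly surjective on $\HH^0(M)$. These complexes $E$ then generate $\Dqc(X)$. A stack with affine diagonal and the compact resolution property has amplitude $0$.

\begin{maintheorem}\label{T:C}
Let $S$ be a noetherian algebraic space of finite dimension $d$ and let $X$ be a noetherian algebraic stack of finite type over $S$. Suppose that every point of $S$ has a Nisnevich neighborhood $\Spec A\to S$ with $\amp(X\times_S\Spec A)\leq a$. Then
\[
\amp(X)\leq a+d,
\]
and $\K(X)$ is generated by compact complexes of length $\leq a+d$.
\end{maintheorem}

By Theorem~\ref{T:B}, the loss of $d$ already occurs for Zariski coverings.

\subsection*{Two-term complexes}
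In topological K-theory, a shortage of vector bundles is repaired by Fredholm operators between two Hilbert bundles; see \cite[\S2]{Tot} and \cite{FHT}. Their algebraic counterparts are perfect complexes of length $1$. These do not suffice in general, by Theorem~\ref{T:B}. They do suffice over an affine moduli space of any dimension.

\begin{maintheorem}\label{T:D}
Let $X$ be an algebraic stack of finite type over a field, with affine diagonal and with an affine good moduli space. Then $\amp(X)\leq 1$.
\end{maintheorem}

This is also optimal: a $\Gm$-gerbe of infinite order over an affine normal surface does not have the resolution property \cite[Ex.~3.12]{EHKV}, \cite[\S1]{Tot}.

\subsection*{Obstruction theories}
A perfect obstruction theory \cite{BF} on an algebraic stack is a morphism $E\to\LL$ to the cotangent complex, where $E$ is perfect of Tor-amplitude in $[-1,1]$ and the cone lies in degrees $\leq -2$. Every quasi-projective scheme has one. The proof of Theorem~\ref{T:B} gives the following (see Corollary~\ref{C:obs} for a stronger statement).

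\begin{corollary*}
Over every field of characteristic zero there is an algebraic stack of finite type, with affine diagonal and good moduli space $(\PP^1)^3$, that has no perfect obstruction theory. It admits no closed immersion into a quasi-smooth derived algebraic stack.
\end{corollary*}

\subsection*{Related results}
The resolution property was characterized by Totaro \cite{Tot} and Gross \cite{Gro}. The classical counterexamples with affine diagonal are the gerbes mentioned above and the classifying stack of a non-isotrivial torus over a nodal curve \cite[Exp.~X, 1.6]{SGA3}; see also the discussion in \cite{BHM}. They concern length $0$ only. Example~\ref{E:torus} is a higher-dimensional version of the second one.

The construction of compact generators by extension from open subsets is due to Thomason \cite{TT} and Neeman \cite{Nee}. It was developed by Bondal--Van den Bergh \cite{BB}, To\"en \cite{Toe} and Hall--Rydh \cite{HR}. We use the descent theorem of \cite{HR} as an input. Approximation by compact complexes \cite{LN,HLLP} shows that every coherent sheaf in Theorem~\ref{T:A} is $\HH^0$ of a perfect complex, but does not bound its length.

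Two ideas come from other contexts. The proof of Theorem~\ref{T:C} uses bounds that vary with the codimension of the point, as in the theory of perverse coherent sheaves \cite{AB}. The proof of Theorem~\ref{T:D} uses the cone of an operator $1-\kappa$. This is modeled on Mather's mapping torus \cite{Mat}, and the construction of $\kappa$ resembles Whitehead's treatment of idempotent ideals \cite{Whi}.

\subsection*{Remaining questions}
Our lower bounds use weights of tori, and so they need infinite stabilizers. We do not know whether the amplitude of separated schemes of finite type over a field is bounded independently of the dimension. In particular, we do not address \cite[Question~1]{Tot}.

\subsection*{Contents of this paper}
In \S\ref{S:amp} we collect the formal properties of the amplitude. In \S\ref{S:local} we shorten complexes over a local ring, and in \S\ref{S:global} we globalize the procedure. Affine good moduli spaces are treated in \S\ref{S:affine}. The examples are constructed in \S\ref{S:examples}. The main theorems and their applications are deduced in \S\ref{S:main}.

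\subsection*{Notations and assumptions}
We use the conventions of \cite{HR}. Noetherian stacks and spaces are quasi-compact and quasi-separated. Functors on complexes are derived, and the grading is cohomological. We write $\Dqc(X)^c$ for the compact objects of $\Dqc(X)$ and $\K(X)$ for their Grothendieck group. Filtered colimits are taken in the $\infty$-categorical enhancement of $\Dqc(X)$ \cite[\S1.4]{HR}. Cohomology sheaves commute with them, and every object of a compactly generated category is a filtered colimit of compact objects.

Let $X\to S$ be a morphism. The base changes of $X$ and of $M\in\Dqc(X)$ along $\Spec A\to S$ are denoted $X_A$ and $M_A$. For a closed subset $Z\subseteq|S|$, we write $\D_Z(X)\subseteq\Dqc(X)$ for the complexes supported over $Z$. A Nisnevich neighborhood of a point is an \'etale neighborhood with trivial residue field extension.

\section{The amplitude of an algebraic stack}\label{S:amp}
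Let $X$ be a noetherian algebraic stack. We abbreviate Tor-amplitude to amplitude. A perfect complex $P$ has amplitude in $[p,q]$ if and only if its pullback to every field-valued point has cohomology only in degrees $[p,q]$. The points where this holds form an open subset of $|X|$. If $P$ has amplitude in $[p,q]$, then $P^\vee$ has amplitude in $[-q,-p]$. If in addition $\HH^q(P)=0$, then $P$ has amplitude in $[p,q-1]$.

Compact complexes are perfect, and the tensor product of a compact complex with a perfect complex is compact \cite[Lem.~4.4]{HR}. The dual of a compact complex $P$ is compact, since it is a retract of $P^\vee\otimes P\otimes P^\vee$.

\begin{definition}
We write $\amp(X)\leq n$ if, for every $M\in\Dqc(X)$, the sheaf $\HH^0(M)$ is the sum of the images of the maps $\HH^0(E)\to\HH^0(M)$, where $E\to M$ runs over the morphisms from compact complexes of amplitude in $[-n,0]$.
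\end{definition}

The stack $X$ has the \emph{compact resolution property} if every quasi-coherent sheaf is a quotient of a direct sum of vector bundles that are compact in $\Dqc(X)$. This property ascends along quasi-affine morphisms and descends along finite flat surjections \cite[Lem.~7.1, Rem.~7.2]{HR}.

\begin{lemma}\label{L:basic}
Let $X$ be a noetherian algebraic stack and let $n\geq0$.
\begin{enumerate}
\item If $\amp(X)\leq n$, then the compact complexes of amplitude in $[-n,0]$ generate $\Dqc(X)$.
\item Suppose that $\Dqc(X)$ is compactly generated, and that every compact $N$ receives a morphism, surjective on $\HH^0$, from a compact complex of amplitude in $[-n,0]$. Then $\amp(X)\leq n$.
\item If $g\colon Y\to X$ is affine and $Y$ is noetherian, then $\amp(Y)\leq\amp(X)$.
\item If $X$ has affine diagonal and the compact resolution property, then $\amp(X)=0$.
\end{enumerate}
\end{lemma}
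\begin{proof}
For (1), apply the definition to the shifts of a non-zero complex. For (2), write $M$ as a filtered colimit of compact objects. For (3), note that $g^*$ preserves compactness and bounds on the amplitude, that $g_*$ is t-exact, and that every quasi-coherent sheaf $F$ on $Y$ is a quotient of the underived pullback of $g_*F$.

In (4), the category $\Dqc(X)$ is compactly generated, and every bounded below object is represented by a complex of quasi-coherent sheaves \cite[Prop.~8.4 and its proof]{HR}. Represent a compact $N$ in this way. Some compact vector bundle maps to the sheaf of $0$-cocycles and surjects onto $\HH^0(N)$. Now apply (2).
\end{proof}

We need the localization theorem in the following form \cite[Thm.~2.1, Cor.~0.10]{Nee}; see also \cite[Thm.~3.12, Lem.~3.3]{HR}.

\begin{theorem}[Thomason, Neeman]\label{T:TN}
Let $\cS$ be a compactly generated triangulated category and let $\cL$ be the localizing subcategory generated by a set of compact objects. Then $\cL^c$ is the thick closure of this set, and the functor $\cL^\perp\to\cS/\cL$ is an equivalence. The functor $\cS^c/\cL^c\to(\cS/\cL)^c$ is fully faithful with dense image. Consequently,
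\begin{enumerate}
\item every object of $(\cS/\cL)^c$ with trivial class in $\K$ lifts to $\cS^c$; and
\item the kernel of $\K(\cS^c)\to\K((\cS/\cL)^c)$ is the image of $\K(\cL^c)$.
\end{enumerate}
\end{theorem}

Part (2) uses that $\K$ is right exact on Verdier quotients and injective on dense subcategories \cite[Cor.~2.3]{Tho}.

\section{Shortening complexes over a local ring}\label{S:local}
In this section $(R,\m)$ is a noetherian local ring of dimension $e$, and $Y$ is a noetherian algebraic stack over $R$ with $\amp(Y)\leq a$. Put
\[
n=a+e.
\]
Let $\D_\m(Y)$ be the category of complexes supported on the closed fiber, and let $\cK=\D_\m(Y)\cap\Dqc(Y)^c$.

\begin{definition}
Let $P$ be a compact complex on $Y$. A \emph{modification} of $P$ is a morphism $P'\to P$ that is surjective on $\HH^0$ and whose cone lies in $\cK$. We say that $P$ is \emph{prepared} if $P_{R_\p}$ has amplitude in $[-(a+\hgt\p+1),0]$ for every prime $\p\neq\m$.
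\end{definition}

A composition of modifications is a modification. A modification of a prepared complex is prepared, and every object of $\cK$ is prepared.

\begin{lemma}\label{L:koszul}
Let $M\in\D_\m(Y)$ and let $\HH^0(M)\to F$ be a surjection onto a coherent sheaf. There is a morphism $K\to M$, where $K\in\cK$ has amplitude in $[-n,0]$, such that $\HH^0(K)\to F$ is surjective.
\end{lemma}
\begin{proof}
There is a morphism $\phi\colon E\to M$, with $E$ compact of amplitude in $[-a,0]$, such that $\HH^0(E)\to F$ is surjective. Let $f_1,\dots,f_e$ be a system of parameters of $R$. By compactness,
\[
\Hom(E,M)[1/f_1]=\Hom(E,M[1/f_1])=0.
\]
So some power $f_1^r$ kills $\phi$, and $\phi$ extends to the cone of $f_1^r\colon E\to E$. This cone is compact, so we can repeat the argument with $f_2,\dots,f_e$. We obtain an extension of $\phi$ to the tensor product $K$ of $E$ with a Koszul complex on powers of the $f_i$.
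\end{proof}

\begin{lemma}\label{L:top}
Every prepared complex $P$ has a modification $P'\to P$ with $P'\in\Dqc^{\leq0}(Y)$.
\end{lemma}
\begin{proof}
Suppose that $P\in\Dqc^{\leq b}(Y)$ with $b>0$. It is enough to find a modification in $\Dqc^{\leq b-1}(Y)$. The coherent sheaf $\HH^b(P)$ is supported on the closed fiber, so it is killed by a system of parameters. Let $T$ be the tensor product of $P$ with the Koszul complex of this system, placed in degrees $[-e,0]$. Then $T\in\cK\cap\Dqc^{\leq b}(Y)$, and $P\to T$ is an isomorphism on $\HH^b$.

For $i=b-1,\dots,0$ in turn, use Lemma~\ref{L:koszul} to choose $K[-i]\to T$ that is surjective on $\HH^i$, and replace $T$ by the cone. This kills $\HH^i(T)$ and does not change the cohomology in higher degrees. At the end, $P\to T$ is still an isomorphism on $\HH^b$, and $\HH^i(T)=0$ for $0\leq i<b$. The fiber of $P\to T$ is the required modification.
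\end{proof}

\begin{lemma}\label{L:bottom}
Let $P$ be a prepared complex of amplitude in $[-c,0]$, where $c>n$. There is a triangle
\[
P'\to P\to K^\vee[c]
\]
in which $K\in\cK$ has amplitude in $[-n,0]$ and $P'$ has amplitude in $[-c+1,0]$. The morphism $P'\to P$ is a modification.
\end{lemma}
\begin{proof}
The dual $N=P^\vee$ has amplitude in $[0,c]$. Let $j$ be the inclusion of the complement of the closed fiber. We claim that
\begin{equation}\label{E:vanish}
\HH^c(j_*j^*N)=0.
\end{equation}
It suffices to show that $R^pj_*j^*\HH^q(N)=0$ when $p\geq0$ and $p+q=c$. Let $M$ be the module of sections of $\HH^q(N)$ over an affine scheme that is smooth over $Y$. We regard $M$ as an $R$-module. If $\p\neq\m$ and $M_\p\neq0$, then $q\leq a+\hgt\p+1$, because $P$ is prepared. Hence
\[
\dim R/\p\leq e-\hgt\p\leq n+1-q\leq p.
\]
If $p=0$, there is no such prime, and $j^*\HH^q(N)=0$. If $p>0$, the sections of $R^pj_*j^*\HH^q(N)$ are $H^{p+1}_\m(M)$. This group is zero by Grothendieck's vanishing theorem, since $M$ is a union of finitely generated $R$-modules of dimension $\leq p$. This proves \eqref{E:vanish}.

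Let $N_0\in\D_\m(Y)$ be the fiber of $N\to j_*j^*N$. By \eqref{E:vanish}, the map $\HH^c(N_0)\to\HH^c(N)$ is surjective. Lemma~\ref{L:koszul} therefore gives a morphism $K[-c]\to N$ that is surjective on $\HH^c$. Let $N'$ be its cone. It is an extension of $K[1-c]$ by $N$, and $K[1-c]$ has amplitude in $[c-1-n,c-1]\subseteq[0,c]$. Since $\HH^c(N')=0$, the complex $N'$ has amplitude in $[0,c-1]$.

Put $P'=N'^\vee$. Dualizing gives the triangle. Finally, $K^\vee[c]$ lies in degrees $\leq n-c<0$, so $P'\to P$ is surjective on $\HH^0$.
\end{proof}

To extend a modification beyond the local ring, we will need its cone to have trivial class. This costs one more term, which explains the $+1$ in the definition of a prepared complex.

\begin{proposition}\label{P:local}
Let $P$ be a prepared complex on $Y$.
\begin{enumerate}
\item There is a modification $P'\to P$ with $P'$ of amplitude in $[-n,0]$.
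\item The group $\K(\cK)$ is generated by objects of amplitude in $[-n,0]$.
\item There is a modification $P''\to P$ with $P''$ of amplitude in $[-n-1,0]$, whose cone has trivial class in $\K(\cK)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), apply Lemma~\ref{L:top} and then apply Lemma~\ref{L:bottom} repeatedly. For (2), shift a given object of $\cK$ into degrees $\leq0$ and apply Lemma~\ref{L:bottom} repeatedly. Each cone $K^\vee[c]$ is a shift of $K^\vee[n]$, which has amplitude in $[-n,0]$.

For (3), let $T$ be the cone of the modification in (1). By (2), we can write $[T]=[T_1]-[T_2]$, where $T_1,T_2\in\cK$ have amplitude in $[-n,0]$. Put $P''=P'\oplus T_1\oplus T_2[1]$ and map the last two summands to $P$ by zero. The cone is $T\oplus T_1[1]\oplus T_2[2]$, which has trivial class.
\end{proof}

\section{Extension of modifications}\label{S:global}
In this section $X\to S$, $a$ and $d$ are as in Theorem~\ref{T:C}.

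\begin{lemma}\label{L:supports}
For every closed $Z\subseteq|S|$, the category $\D_Z(X)$ is generated by objects that are compact in $\Dqc(X)$.
\end{lemma}
\begin{proof}
Consider the presheaf $S'\mapsto\Dqc(X\times_SS')$ on separated \'etale $S$-spaces of finite presentation. It satisfies the axioms of the descent theorem \cite[Thm.~6.9]{HR}, because $\Dqc$ does \cite[proof of Thm.~C]{HR}. That theorem reduces the assertion to the same assertion for all such spaces $S'$ over one affine \'etale covering $\Spec A\to S$.

By hypothesis and Lemma~\ref{L:basic}(1), we can choose the covering so that $\Dqc(X_A)$ is compactly generated. Each $S'$ is quasi-affine. So the pullbacks of the generators compactly generate $\Dqc(X\times_SS')$ \cite[Lem.~8.2]{HR}. A closed subset of $S'$ is cut out by finitely many global functions. Tensoring the generators with the Koszul complex of these functions gives generators with the required support \cite[Lem.~4.10]{HR}.
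\end{proof}

Fix a point $s\in|S|$ with closure $Z$. Choose a Nisnevich neighborhood $(\Spec A,\p)$ of $s$ with $\amp(X_A)\leq a$. Let $Z'\subseteq\Spec A$ be the preimage of $Z$. After shrinking $\Spec A$, we may assume that $Z'\to Z$ is an open immersion of reduced spaces. Let $R=A_\p$, with maximal ideal $\m$, and let $i\colon X_R\to X$ be the projection. By Lemma~\ref{L:basic}(3), the results of \S\ref{S:local} apply to $Y=X_R$. The category $\D_\m(X_R)$ is generated by $\cK$ (Lemma~\ref{L:koszul}), so its compact objects are exactly the objects of $\cK$.

Let $\cL\subseteq\D_Z(X)$ be the localizing subcategory generated by the compact complexes that are supported over proper closed subsets of $Z$. These complexes form a thick subcategory, so they are exactly the objects of $\cL^c$.

\begin{lemma}\label{L:quotient}
If $T\in\D_\m(X_R)$, then $i_*T\in\D_Z(X)$ and the counit $i^*i_*T\to T$ is an isomorphism. The functor $i^*$ induces an equivalence $\D_Z(X)/\cL\simeq\D_\m(X_R)$.
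\end{lemma}
\begin{proof}
For $g\in A\setminus\p$, let $V_g\subseteq S$ be the image of $\Spec A_g$, and let $X_g=X\times_SV_g$. Then $X_{A_g}\to X_g$ is an \'etale neighborhood of the preimage of $Z$. Pullback and pushforward along it are therefore inverse equivalences on complexes supported over $Z$ \cite[Ex.~5.6]{HR}. The first assertion follows by factoring $i$ as
\[
X_R\to X_A\to X_1\to X,
\]
since the first morphism is a localization and the last is an open immersion.

In particular, $i^*\colon\D_Z(X)\to\D_\m(X_R)$ is essentially surjective. It kills $\cL$. It remains to show that it is fully faithful on $\cL^\perp$. Let $M\in\cL^\perp$ and let $j\colon X_g\to X$ be the inclusion. The fiber of $M\to j_*j^*M$ lies in $\D_{Z\setminus V_g}(X)$. It is also right orthogonal to this category, which is contained in $\cL$ by Lemma~\ref{L:supports}. Hence $M\simeq j_*j^*M$. For every compact $Q\in\D_Z(X)$ we obtain
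\[
\Hom_X(Q,M)=\Hom_{X_g}(j^*Q,j^*M)=\Hom_{X_{A_g}}(Q_{A_g},M_{A_g}).
\]
By compactness, the colimit of the right-hand side over $g$ is $\Hom(Q_R,M_R)$. Thus $\Hom(Q,M)\to\Hom(Q_R,M_R)$ is bijective for compact $Q$. By Lemma~\ref{L:supports}, it is bijective for all $Q\in\D_Z(X)$.
\end{proof}

\begin{lemma}\label{L:extend}
Let $P$ be a compact complex on $X$ and let $P'\to P_R$ be a modification with cone $T$. Suppose that $s$ is closed or that $[T]=0$ in $\K(\cK)$. Then there is a triangle of compact complexes
\[
\widetilde P\to P\to\widetilde T
\]
on $X$ that pulls back to $P'\to P_R\to T$, such that $\widetilde T\in\D_Z(X)$ and $\widetilde P\to P$ is surjective on $\HH^0$.
\end{lemma}
\begin{proof}
There is a compact $T_0\in\D_Z(X)$ with $i^*T_0\simeq T$. This follows from Lemma~\ref{L:quotient}, using $\cL=0$ in the first case and Theorem~\ref{T:TN}(1) in the second. The fiber of $T_0\to i_*T$ is killed by $i^*$, so it lies in $\cL$. Write it as a filtered colimit of objects $L_\lambda\in\cL^c$, and let $T_\lambda$ be the cone of $L_\lambda\to T_0$. Then $i_*T$ is the filtered colimit of the compact complexes $T_\lambda$, and each map $i^*T_\lambda\to T$ is an isomorphism.

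Let $\tau\colon P\to i_*T$ be adjoint to $P_R\to T$. We claim that $\HH^0(\tau)=0$. The cohomology sheaves of $T$ are coherent, so they are killed by a power $\m^r$. The morphism $\Spec R/\m^r\to S$ is affine: its base change to an affine \'etale $S$-scheme is quasi-compact, separated and \'etale over an artinian ring. It follows that $\HH^0(i_*T)=i_*\HH^0(T)$. Thus $\HH^0(\tau)$ is adjoint to $\HH^0(P_R)\to\HH^0(T)$, which is zero because $P'\to P_R$ is surjective on $\HH^0$.

Since $P$ is compact, $\tau$ factors through some $T_\lambda$. Since $\HH^0(P)$ is coherent, the map $\HH^0(P)\to\HH^0(T_\lambda)$ is zero after increasing $\lambda$. Take $\widetilde T=T_\lambda$.
\end{proof}

We now let the point $s$ vary. The next theorem is the main technical result.

\begin{theorem}\label{T:technical}
Let $N$ be a compact complex on $X$, supported over a closed subset $W\subseteq|S|$.
\begin{enumerate}
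\item There is a morphism $E\to N$, surjective on $\HH^0$, where $E$ is compact, is supported over $W$, and has amplitude in $[-(a+d),0]$.
\item The class $[N]$ lies in the subgroup $\Gamma\subseteq\K(X)$ generated by the compact complexes of length $\leq a+d$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $t\in|S|$, let $e(t)$ be the dimension of the local ring at $t$, computed on an \'etale chart. This function increases strictly under proper specialization. In particular, $t$ is closed if $e(t)=d$. Put
\[
c(t)=a+\min\{e(t)+1,d\}.
\]
Call a compact complex \emph{short at $t$} if it has amplitude in $[-c(t),0]$ over an open neighborhood of $t$.

Let $U\subsetneq S$ be an open subspace containing $S\setminus W$. Let $P$ be a compact complex that is supported over $W$ and is short at every point of $U$. We construct a morphism $\widetilde P\to P$, surjective on $\HH^0$, where $\widetilde P$ has the same properties for a strictly larger open subspace.

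Let $s$ be a generic point of $S\setminus U$, and choose $Z$, $A$ and $R$ as above. Then $Z\subseteq W$. A non-maximal prime $\mathfrak q$ of $R$ maps to a point $t\in U$ with $e(t)=\hgt\mathfrak q$. Hence $P_R$ is prepared. If $e(s)=d$, apply Proposition~\ref{P:local}(1). If $e(s)<d$, apply Proposition~\ref{P:local}(3). In both cases we obtain a modification of $P_R$ with amplitude in $[-c(s),0]$ to which Lemma~\ref{L:extend} applies. Let
\begin{equation}\label{E:step}
\widetilde P\to P\to\widetilde T
\end{equation}
be the resulting triangle on $X$.

The complex $\widetilde P$ is supported over $W$ and agrees with $P$ over $U$. The closed subset of $|X|$ where it does not have amplitude in $[-c(s),0]$ has empty preimage in $X_R$. By quasi-compactness, it has empty preimage in some $X_{A_g}$ with $g\notin\p$. So $\widetilde P$ has amplitude in $[-c(s),0]$ over an open neighborhood $V$ of $s$. Shrink $V$ so that $V\setminus U\subseteq Z$. Since $c(t)\geq c(s)$ for $t\in Z$, the complex $\widetilde P$ is short at every point of $U\cup V$.

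Start with $P=N$ and $U=S\setminus W$. Since $S$ is noetherian, we reach $U=S$ after finitely many steps. As $c(t)\leq a+d$ for all $t$, this proves (1).

We prove (2) by noetherian induction on $W$. It is enough to show that $[\widetilde T]\in\Gamma$ for each triangle \eqref{E:step}. If $e(s)<d$, then $\widetilde T_R$ has trivial class in $\K(\cK)$. By Theorem~\ref{T:TN}(2), the class $[\widetilde T]$ comes from a complex supported over a proper closed subset of $Z$, so it lies in $\Gamma$ by induction. If $e(s)=d$, then $i^*\colon\D_Z(X)\to\D_\m(X_R)$ is an equivalence. It preserves and reflects the amplitude of compact objects, since amplitude can be tested at points. Now apply Proposition~\ref{P:local}(2).
\end{proof}

\section{Affine good moduli spaces}\label{S:affine}
We use the following structure theorem \cite[Thm.~6.1]{AHR} (Theorem~13.1 in earlier versions).

\begin{theorem}[Alper--Hall--Rydh]\label{T:AHR}
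Let $X$ be an algebraic stack of finite type over a field, with affine diagonal and with a good moduli space $S$. There is an \'etale covering $\Spec B\to S$ such that $X_B$ is the quotient of an affine scheme by some $\GL_m$.
\end{theorem}

In this situation $S$ is noetherian, and the pushforward along $X\to S$ is t-exact \cite[Thm.~4.16, Rem.~3.5]{Alp}. So $X$ and $X_B$ are concentrated, and their perfect complexes are compact. In particular, $X_B$ has the compact resolution property. It follows that $\Dqc(X)$ is compactly generated \cite[Prop.~8.4, Thm.~C]{HR}.

For the rest of this section we assume that $S=\Spec A$, and we fix $B$ as in Theorem~\ref{T:AHR}. Global sections on $X_B$ are t-exact. Hence, for every vector bundle $E$ on $X_B$ and every $M\in\Dqc(X_B)$,
\begin{equation}\label{E:proj}
\Hom(E,M)=\Hom(E,\HH^0(M)),
\end{equation}
and $E$ is projective among quasi-coherent sheaves. For perfect complexes $P$ and $N$ on $X$, flat base change gives $\Hom(P,N)\otimes_AB=\Hom(P_B,N_B)$. Define the $A$-submodule $I(P,N)\subseteq\Hom(P,N)$ as the image of
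\[
H^0\bigl(X,\tau^{\leq0}(P^\vee)\otimes\tau^{\leq0}N\bigr)\to H^0(X,P^\vee\otimes N)=\Hom(P,N).
\]

\begin{lemma}\label{L:ideal}
The submodule $I(P,N)\otimes_AB$ of $\Hom(P_B,N_B)$ consists of the morphisms that factor through a vector bundle placed in degree $0$.
\end{lemma}
\begin{proof}
The definition of $I$ commutes with flat base change, so we work on $X_B$ and drop the subscript. Consider a composition $P\to E\to N$. The first map is a section of $P^\vee\otimes E$, which lifts to $\tau^{\leq0}(P^\vee\otimes E)=\tau^{\leq0}(P^\vee)\otimes E$. The second map lifts to $\tau^{\leq0}N$. So the composition lies in $I$.

Conversely, use \eqref{E:proj} to choose a vector bundle $E$ and a morphism $E\to\tau^{\leq0}N$ that is surjective on $\HH^0$. It remains surjective on $\HH^0$ after tensoring with $\tau^{\leq0}(P^\vee)$. So every element of $I$ comes from $H^0(X_B,P^\vee\otimes E)=\Hom(P,E)$.
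\end{proof}

\begin{lemma}\label{L:cover}
For every perfect complex $N$ on $X$, there are a perfect complex $P$ and a morphism $h\in I(P,N)$ that is surjective on $\HH^0$.
\end{lemma}
\begin{proof}
Choose a vector bundle $E$ on $X_B$ and a morphism $E\to N_B$ that is surjective on $\HH^0$. The projection $g\colon X_B\to X$ is affine and \'etale, so its diagonal is open and closed. Hence $E$ is a direct summand of $g^*g_*E$. Write $g_*E$ as a filtered colimit of perfect complexes. Since $E$ is compact, it is a direct summand of $Q_B$ for some perfect complex $Q$ on $X$.

By Lemma~\ref{L:ideal}, the composition $Q_B\to E\to N_B$ equals $\sum_{l=1}^mh_l\otimes b_l$ with $h_l\in I(Q,N)$ and $b_l\in B$. The morphism $h=(h_1,\dots,h_m)\colon Q^{\oplus m}\to N$ is surjective on $\HH^0$, because this holds over $B$.
\end{proof}

\begin{proposition}\label{P:twoterm}
For every perfect complex $N$ on $X$, there is a morphism $C\to N$, surjective on $\HH^0$, where $C$ is perfect of amplitude in $[-1,0]$.
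\end{proposition}
\begin{proof}
Apply Lemma~\ref{L:cover} twice. This gives $h\in I(P,N)$ and $t\in I(P',P)$, both surjective on $\HH^0$. We claim that $h$ lies in the image of
\[
\Hom(P,P')\to\Hom(P,N),\qquad u\mapsto htu.
\]
This can be checked after the faithfully flat base change to $B$. There $h$ factors as $P_B\to E\to N_B$ with $E$ a vector bundle. Since $ht$ is surjective on $\HH^0$, the map $E\to N_B$ lifts to $P'_B$ by \eqref{E:proj}. This proves the claim.

Choose $u$ with $htu=h$. Put $\kappa=tu\colon P\to P$, and let $C$ be the cone of $1-\kappa$. Since $h(1-\kappa)=0$, the morphism $h$ factors through a morphism $C\to N$, which is then surjective on $\HH^0$.

Over $B$, the endomorphism $\kappa$ factors through a vector bundle, because $t$ does. So at every geometric point $x$ it acts as zero on $H^q(x^*P)$ for $q\neq0$. Thus $1-\kappa$ is bijective in these degrees, and $x^*C$ has cohomology only in degrees $-1$ and $0$.
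\end{proof}

\section{Stacks without short generators}\label{S:examples}
\subsection{A smooth stack over the projective line}\label{S:construction}
Let $k$ be a field of characteristic zero. Let $Y$ be the $k$-stack of tuples $(Q,V,W,\alpha,\beta,\theta)$, where $Q$, $V$ and $W$ are vector bundles of ranks $2$, $5$ and $3$, and
\[
\alpha\colon\Sym^2Q\to V,\qquad\beta\colon V\to W,\qquad\theta\colon\det W\xrightarrow{\sim}\det\Sym^2Q.
\]
Thus $Y=[\A^{30}/G]$ for a linear action of the reductive group
\[
G=\{(g_1,g_2,g_3)\in\GL_2\times\GL_5\times\GL_3:\det g_3=(\det g_1)^3\}.
\]
Consider the function $f=\theta\circ\det(\beta\alpha)$ on $Y$. Where $f$ is invertible, $\beta\alpha$ identifies $\Sym^2Q$ with $W$, and $V=\Sym^2Q\oplus\ker\beta$. Hence there is an isomorphism
\begin{equation}\label{E:open}
(Q,\ker\beta,f)\colon\ \{f\neq0\}\xrightarrow{\sim}B\GL_2\times B\GL_2\times\Gm.
\end{equation}
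It follows that $k[f]\subseteq\Gamma(Y,\OO_Y)\subseteq k[f,f^{-1}]$. Since $f$ is not a unit on $Y$, we get $\Gamma(Y,\OO_Y)=k[f]$. So $f\colon Y\to\A^1$ is a good moduli space.

Let $X$ be obtained by gluing two copies $Y_0$ and $Y_\infty$ of $Y$ along the open substack \eqref{E:open}, using the involution
\[
(Q_1,Q_2,f)\mapsto(Q_2,Q_1,f^{-1}).
\]
The two functions glue to a good moduli space $X\to\PP^1$, and $Y_0$ and $Y_\infty$ are the preimages of the standard affine charts. The stack $X$ is smooth, irreducible and of finite type. Its diagonal is affine, because $X\to\PP^1$ has affine diagonal and $\PP^1$ is separated.

We define a morphism $\PP^1\times B\GL_2\times B\GL_2\to X$. For $t\neq\infty$, send $(t,Q_1,Q_2)$ to the object
\[
\bigl(Q_1,\ \Sym^2Q_1\oplus Q_2,\ \Sym^2Q_1,\ t\cdot\mathrm{incl},\ t\cdot\mathrm{pr},\ \mathrm{id}\bigr)
\]
of $Y_0$. For $t\neq0$, use the same formula with $(t^{-1},Q_2,Q_1)$ to obtain an object of $Y_\infty$. When $t$ is invertible, \eqref{E:open} sends these objects to $(Q_1,Q_2,t^6)$ and $(Q_2,Q_1,t^{-6})$. So the two morphisms glue.

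Embed $T=\Gm^2$ in $\GL_2\times\GL_2$ by $(x,y)\mapsto(\diag(x,x^{-1}),\diag(y,y^{-1}))$. We obtain a morphism
\[
\gamma\colon\PP^1\times BT\to X.
\]
We write $(a,b)$ for the character $x^ay^b$ of $T$. At $t=0$ the maps $\alpha$ and $\beta$ vanish. So the restriction of $\gamma$ to $\{0\}\times BT$ factors through $BG_0$, where $G_0=\SL_2\times\SL_5\times\SL_3\subseteq G$, by the homomorphism
\begin{equation}\label{E:cochar}
(x,y)\mapsto\bigl(\diag(x,x^{-1}),\ \diag(x^2,1,x^{-2},y,y^{-1}),\ \diag(x^2,1,x^{-2})\bigr).
\end{equation}
The same holds at $t=\infty$ with $x$ and $y$ interchanged.

\begin{lemma}\label{L:weyl}
Let $T$ act on a representation of $G_0$ through \eqref{E:cochar}. If the weight $(a,b)$ occurs, then a weight $(a',b')$ with $a'\geq2|b|$ occurs.
\end{lemma}
\begin{proof}
The weight $(a,b)$ is the restriction of a weight of the diagonal torus of $G_0$. Represent it by $(p,q,r)\in\Z^2\times\Z^5\times\Z^3$. Then
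\[
a=(p_1-p_2)+2(q_1-q_3)+2(r_1-r_3),\qquad b=q_4-q_5.
\]
The set of weights of the representation is stable under the Weyl group. Permute the entries so that $p_1\geq p_2$, $r_1\geq r_3$, and $q_1$ and $q_3$ are the largest and smallest entries of $q$. The new weight has $a'\geq2(\max q_l-\min q_l)\geq2|b|$.
\end{proof}

\subsection{Extremal weights}
Fix $d\geq1$ and let $P$ be a perfect complex on $X^d$. Its pullback along
\[
\gamma^d\colon(\PP^1)^d\times BT^d\to X^d
\]
is a finite direct sum of weight spaces $P_w$. These are perfect complexes on $(\PP^1)^d$, indexed by $w=((a_1,b_1),\dots,(a_d,b_d))\in(\Z^2)^d$. We call $w$ \emph{full} if $(a_j,b_j)\neq(0,0)$ for every $j$.

\begin{lemma}\label{L:corner}
Let $F$ be a non-zero perfect complex on $(\PP^1)^d$, over any field. Suppose that for each $j$ the support of $F$ misses one of the divisors $t_j=0$ and $t_j=\infty$. Then $F$ has length $\geq d$.
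\end{lemma}
\begin{proof}
The support is proper and is contained in an affine open subscheme, so it is finite. Localize at one of its points. We obtain a non-zero perfect complex with cohomology of finite length over a regular local ring of dimension $d$. By the acyclicity lemma \cite[Lem.~1.8]{PS}, a finite free complex of length $<d$ over this ring with cohomology of finite length is exact.
\end{proof}

\begin{proposition}\label{P:full}
Let $P$ be a perfect complex on $X^d$. If $P_w\neq0$ for some full weight $w$, then $P$ has length $\geq d$.
\end{proposition}
\begin{proof}
Among the full weights with $P_w\neq0$, choose one that maximizes
\[
\|w\|=\sum_{j=1}^d\max\{|a_j|,|b_j|\}.
\]
Fix $j$, and suppose first that $|b_j|\geq|a_j|$. Then $b_j\neq0$. We claim that the support of $P_w$ misses the divisor $t_j=0$.

If not, let $z$ be a geometric point of the support with $t_j(z)=0$. The restriction of $\gamma^d$ to $\{z\}\times BT^d$ factors through the classifying stack of $T^{j-1}\times G_0\times T^{d-j}$. So this group acts on the cohomology of the fiber of $P$ at $z$. Take the subspace on which each factor $T$ with index $l\neq j$ acts by $(a_l,b_l)$. It is a representation of $G_0$ in which the weight $(a_j,b_j)$ occurs. By Lemma~\ref{L:weyl}, we have $P_{w'}\neq0$ for a weight $w'$ that differs from $w$ only in position $j$ and has $a'_j\geq2|b_j|$. Then $w'$ is full and $\|w'\|>\|w\|$. This contradiction proves the claim.

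If instead $|a_j|\geq|b_j|$, the same argument shows that the support misses $t_j=\infty$. By Lemma~\ref{L:corner}, the complex $P_w$ has length $\geq d$. It is a direct summand of a pullback of $P$, so $P$ has length $\geq d$.
\end{proof}

The next example is singular, but it works in every characteristic and the conclusion is stronger.

\begin{example}\label{E:torus}
Let $k$ be any field, and let $C$ be the nodal curve obtained from $\PP^1_k$ by identifying $0$ and $\infty$. The infinite chain of projective lines is an \'etale $\Z$-torsor over $C$. Its $d$-th power is a $\Z^d$-torsor over $C^d$ that is trivial on $(\PP^1)^d$.

Let $\Lambda$ be the ring of integers of a totally real number field of degree $d+1$. Choose multiplicatively independent units $u_1,\dots,u_d$. They define an action of $\Z^d$ on $\Lambda$ that is free on $\Lambda\setminus\{0\}$. Twisting the split torus with character group $\Lambda$ by the torsor gives a torus $\mathcal T$ over $C^d$. The stack $B\mathcal T$ has affine diagonal and good moduli space $C^d$.

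We claim that $\mathcal T$ acts trivially on the cohomology of every perfect complex $P$ of length $<d$ on $B\mathcal T$. The pullback of $P$ over $(\PP^1)^d$ is a finite sum of weight spaces $P_w$ with $w\in\Lambda$. With a suitable orientation of the chains, the gluing identifies the restriction of $P_w$ to $t_j=\infty$ with the restriction of $P_{u_jw}$ to $t_j=0$. Suppose that $P_v\neq0$ for some $v\neq0$. Among the weights $w=u_1^{m_1}\cdots u_d^{m_d}v$ with $P_w\neq0$, choose one that maximizes $\sum m_j$. Then $P_{u_jw}=0$ for all $j$. So the support of $P_w$ misses every divisor $t_j=\infty$, contrary to Lemma~\ref{L:corner}.

Thus all fibers of $P$ have weight $0$. \'Etale-locally on $C^d$ the complex $P$ splits by weight, and the claim follows. In particular, complexes of length $<d$ do not generate $\Dqc(B\mathcal T)$.
\end{example}

\section{Proofs of the main theorems and applications}\label{S:main}

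\begin{proof}[Proof of Theorem~\ref{T:C}]
By Lemma~\ref{L:supports}, the category $\Dqc(X)$ is compactly generated. Apply Theorem~\ref{T:technical} with $W=|S|$, and then Lemma~\ref{L:basic}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Let $S$ be the good moduli space, and choose $\Spec B\to S$ as in Theorem~\ref{T:AHR}. Let $s\in|S|$. An \'etale covering of a henselian local scheme is refined by a finite \'etale covering. By a limit argument, there are a Nisnevich neighborhood $\Spec A$ of $s$, a finite \'etale surjection $\Spec A'\to\Spec A$, and an $S$-morphism $\Spec A'\to\Spec B$. The compact resolution property ascends from $X_B$ to $X_{A'}$ and descends to $X_A$. Hence $\amp(X_A)=0$ by Lemma~\ref{L:basic}(4).

Theorem~\ref{T:C} now gives $\amp(X)\leq d$ and the assertion about $\K(X)$. Generation of $\Dqc(X)$ follows from Lemma~\ref{L:basic}(1). The last assertion is the definition of the amplitude, applied to a coherent sheaf.
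\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
Let $X$ be the stack of \S\ref{S:construction}. Restrict $\gamma^d$ to the point $(1,\dots,1)$ and take the weight space of the full weight $w=((2,0),\dots,(2,0))$. This defines a triangulated functor
\[
\Phi\colon\Dqc(X^d)\to\D(k)
\]
that preserves coproducts and perfect complexes. By Proposition~\ref{P:full}, it kills every perfect complex of length $<d$.

The cotangent complex $\LL_X$ is perfect, since $X$ is smooth. Its fiber at a point of \eqref{E:open} is $k\oplus(\mathfrak{gl}_2\oplus\mathfrak{gl}_2)^\vee[-1]$, in which the weight $(2,0)$ occurs exactly once. Hence $\Phi(\LL_X^{\boxtimes d})\simeq k[-d]$. So the complexes of length $<d$ lie in the proper localizing subcategory $\ker\Phi$. They are compact, so they do not generate $\Dqc(X^d)$. Their classes lie in the kernel of the non-zero homomorphism $\chi\circ\Phi\colon\K(X^d)\to\Z$, so they do not generate $\K(X^d)$.
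\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:D}]
Combine Proposition~\ref{P:twoterm} with Lemma~\ref{L:basic}(2).
\end{proof}

Theorems~\ref{T:A} and~\ref{T:B} show that $\amp(X^d)=d$ for the stack $X$ of \S\ref{S:construction}. So every positive integer is the amplitude of a smooth stack with affine diagonal. Theorems~\ref{T:C} and~\ref{T:D} can also be combined.

\begin{corollary}
In Theorem~\ref{T:A}, suppose that the good moduli space has an affine morphism to an algebraic space $S_0$ of finite type and of dimension $r$. Then $\amp(X)\leq r+1$.
\end{corollary}
\begin{proof}
For every \'etale $\Spec A\to S_0$, the good moduli space of $X_A$ is affine. Apply Theorem~\ref{T:C} to $X\to S_0$ with $a=1$.
\end{proof}

\begin{corollary}\label{C:finite}
Let $X$ be a noetherian algebraic space, or an algebraic stack of finite type over a field with finite inertia and quasi-compact diagonal. If $X$ has dimension $d<\infty$, then $\amp(X)\leq d$, and $\Dqc(X)$ has a single compact generator of amplitude in $[-d,0]$.
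\end{corollary}
\begin{proof}
For an algebraic space, apply Theorem~\ref{T:C} with $S=X$ and $a=0$. In the second case, let $S$ be the coarse moduli space. The morphism $X\to S$ is proper and quasi-finite, with finite diagonal. Let $R$ be the henselian local ring at a point of $S$. The stack $X_R$ has a quasi-finite flat presentation by an affine scheme $U$ \cite[Thm.~7.1]{Ryd}. Let $U_0\subseteq U$ be the open and closed part that is finite over $R$ and contains the closed fiber. Then $U_0\to X_R$ is finite, flat and surjective. It spreads out to a finite flat covering of $X_A$ by an affine scheme, for some Nisnevich neighborhood $\Spec A$. So $X_A$ has the compact resolution property, and Theorem~\ref{T:C} applies with $a=0$.

In both cases $\Dqc(X)$ has a compact generator \cite[Thm.~A]{HR}. It lies in the thick closure of finitely many compact complexes of amplitude in $[-d,0]$. Their direct sum is a generator.
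\end{proof}

\begin{example}[Derived Azumaya algebras]\label{E:azumaya}
Let $S$ be a noetherian algebraic space of dimension $d$. Let $X\to S$ be the $\Gm$-gerbe of a class $\alpha\in H^2(S,\Gm)$. It is \'etale-locally trivial, so the proof of Theorem~\ref{T:A} gives $\amp(X)\leq d$. The weight one summands of the generators generate the category of $\alpha$-twisted complexes. This category has a compact generator \cite[Ex.~9.3]{HR}, and hence one of amplitude in $[-d,0]$. Its endomorphism algebra is a derived Azumaya algebra \cite[Prop.~4.6]{Toe}. Thus every class in $H^2(S,\Gm)$ is represented by a derived Azumaya algebra of amplitude in $[-d,d]$.
\end{example}

\begin{corollary}\label{C:obs}
Let $k$ be a field of characteristic zero and let $d\geq1$. There is an algebraic stack $X'$ of finite type over $k$, with affine diagonal and good moduli space $(\PP^1)^d$, with the following property. If $E$ is perfect and $E\to\LL_{X'}$ has cone in degrees $\leq-1$, then $E$ has length $\geq d$.
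\end{corollary}
\begin{proof}
Let $X$ be the stack of \S\ref{S:construction}. The origin of $Y_0$ gives a closed immersion $\iota\colon BG^d\to X^d$. Let $F=Q^{\boxtimes d}$, a representation of $G^d$ without invariants. Let $X'$ be the trivial square-zero extension of $X^d$ by $\iota_*F$. It has affine diagonal and the same good moduli space as $X^d$.

Let $\sigma\colon X^d\to X'$ be the inclusion. It is a section of the projection, so
\[
\sigma^*\LL_{X'}\simeq\LL_{X^d}\oplus\sigma^*\LL_{X'/X^d}.
\]
The second summand lies in degrees $\leq0$, and its $\HH^0$ is $\iota_*F$. Hence $F$ is a direct summand of $\HH^0(\iota^*\sigma^*\LL_{X'})$. The hypothesis on the cone is preserved by pullback, so $\HH^0(\iota^*\sigma^*E)$ surjects onto $F$. The full weight $((1,0),\dots,(1,0))$ occurs in $F$. By Proposition~\ref{P:full}, the complex $\sigma^*E$ has length $\geq d$, and so does $E$.
\end{proof}

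The corollary in the introduction is the case $d=3$. A perfect obstruction theory would be a morphism as above with $E$ of length $\leq2$. So would the morphism $g^*\LL_Z\to\LL_{X'}$ attached to a closed immersion $g\colon X'\to Z$ into a quasi-smooth derived algebraic stack, since $\LL_Z$ has amplitude in $[-1,1]$.

\end{document}
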